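# The secret-key capacity is not additive: activation of bound information

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical secret-key capacity with unlimited two-way public discussion is not additive. An explicit source on $4\times4\times4$ symbols has capacity zero, yet for every $\varepsilon>0$, copies of it raise the capacity of another source from below $\varepsilon$ to above $1/\varepsilon$. The same holds for channels. We also characterize the sources that are useless in every combination: they are exactly those on which the Gohari–Anantharam upper bound vanishes. The explicit source shows that this bound is not tight, and it refutes the conjectured criterion for when key agreement is possible.

## 1. Introduction

Tahmasbi and Bloch [1] leave a gap between their bounds on covert key generation, and they name a basic obstacle. Even without covertness or an active warden, tight converses are hard to obtain once public discussion is interactive. This problem goes back to Maurer [2] and Ahlswede and Csiszár [3].

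Write $S(P)$ for the secret-key capacity of a finite source $P_{XYZ}$, and $C(W)$ for that of a finite channel $W(y,z|x)$. Alice holds $X$, Bob holds $Y$, and Eve holds $Z$. Let $P_W$ be the source obtained from $W$ with uniform input, so that $S(P_W)\le C(W)$.

### Previous results

A *test* is a channel from $(X,Y)$ to a pair of finite variables $(U,V)$, applied with fresh randomness. The best known general upper bound on $S$ is due to Gohari and Anantharam [4]:
$$S\le\Psi:=\inf_J\Big\{I(X;Y|J)+\sup_{\text{tests}}\big[H(U|V,Z)-H(U|V,J)\big]\Big\}.$$

Call a source **dominated** if there is a random variable $J$, on any alphabet, such that $X$ and $Y$ are independent given $J$ and
$$H(U|V,Z)\le H(U|V,J)\quad\text{for every test.}\tag{1}$$
Condition (1) says that $Z$ is less noisy than $J$. Dominated sources have $S=0$ [4, 5]. Abin and Gohari [6, Remark 2], refining a conjecture of Maurer and Wolf, proposed that the converse also holds.

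Pauwels, Gisin and Renner [7] recently used domination to prove that *bound information* exists, as Gisin and Wolf [8] had conjectured. This means a source with $S=0$ and positive intrinsic information.

Prettico and Acín [9] asked whether $S$ is additive and gave evidence that it is not. Whether bipartite bound information can be activated is left open in [7]. Non-additivity is known in other models: with three honest parties [10], for arbitrarily varying wiretap channels without public discussion [11], and for quantum channels [12].

### New results

**Theorem 1.** For a finite source $Q$ the following are equivalent.

- (a) $S(P\otimes Q)=S(P)$ for every finite source $P$.
- (b) $Q$ is dominated.
- (c) $\Psi(Q)=0$.

If they fail, then for every power of two $k\ge2$ there are a channel $W$ and an integer $m$ with
$$C(W)\le20\log k+28,\qquad S(P_W\otimes Q^{\otimes m})\ge \frac k{22}-6\log k-4.\tag{2}$$

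**Theorem 2.** For $x,y,z\in\{\pm1\}^2$ let
$$Q_*(x,y,z)=\frac1{64}\Big[1+\frac{x_1y_1+x_2y_2}{100}+\frac{z_1(x_1+y_1)+z_2(x_2+y_2)+z_1z_2(x_1y_2-x_2y_1)}5\Big].$$
Then $Q_*$ is not dominated, but $S(Q_*)=0$. The channel $W_*(y,z|x)=4Q_*(x,y,z)$ also has $C(W_*)=0$.

Thus $S(Q_*)=0<\Psi(Q_*)$, and the conjecture in [6, Remark 2] is false. Since the intrinsic information is at least $\Psi$, the source $Q_*$ has bound information.

**Corollary 3.** For every $\varepsilon>0$ there are finite sources with
$$S(Q)=0,\qquad S(P)<\varepsilon,\qquad S(P\otimes Q)>1/\varepsilon .$$
The same holds for channels and $C$. Hence no upper bound that is subadditive on products can approximate $S$ or $C$ within a constant factor.

So bound information is of two kinds. The source of [7] is dominated and never helps, whereas $Q_*$ can be activated.

The last theorem shows that non-additivity survives the restrictions on public discussion imposed in [1].

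**Theorem 4.** For every power of two $k\ge 2$ there are channels with
$$C(W_1)\le20\log k+28,\qquad C(W_2)\le4\log k,\qquad C(W_1\otimes W_2)\ge \frac k{22}-4\log k-1 .$$
The lower bound is achieved with only Bob speaking in public, and with
$$D\big(P_{KFZ^n}\,\|\,P^{\rm unif}_{K}\times P^{\rm unif}_{F}\times P_Z^{\otimes n}\big)\to0 .$$
Here $K$ is Bob's key, $F$ is the transcript, and $P_Z$ is Eve's law under uniform input.

If the innocent symbol acts as a uniformly random input, this is secrecy and covertness in the sense of [1].

### The construction in outline

The channel $W$ gives Alice and Bob many pairs of correlated words. All but one pair, indexed by a pointer $G$, are worthless against Eve. The pointer is a joint function of further data held by Alice and Bob.

Eve also holds a list of candidates for the one word she lacks. If the parties reconcile many pairs, or compute $G$ in public, they reveal enough for her to identify the true candidate. Any source that is not dominated lets them compute $G$ without revealing that much.

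## 2. Conventions

Logarithms are binary, and $h$ is the binary entropy. A protocol uses $n$ samples or channel uses, private randomness, and finitely many authenticated public messages. Channel inputs may depend on Alice's whole past. The transcript is $F$, and the outputs are $K,K'\in\{0,1\}^{\kappa_n}$.

A rate $R$ is achievable if $\kappa_n/n\to R$, $\Pr[K\ne K']\to0$ and $\kappa_n-H(K|F,Z^n)=o(n)$. Strong secrecy gives the same capacities [13].

We use three standard facts.

**Factorization.** Multiplying the conditional probabilities of each party's moves gives nonnegative functions $f,g$ with
$$\Pr[x^n,y^n,z^n,F,K,K']=f_{F,K}(x^n)\,g_{F,K'}(y^n)\prod_iW(y_i,z_i|x_i).\tag{3}$$
This remains true when internal variables of the channel are included in $z$.

**One-way distillation** [2, 3]. If a protocol on one sample gives Bob a variable $Y^\circ$, then
$$S\ge H(Y^\circ|\text{Eve's view})-H(Y^\circ|\text{Alice's view}).\tag{4}$$

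**Lindsey's lemma** (see [14]). Let $\mathbb F$ be a field with $L$ elements, and let $\alpha,\beta$ be sub-probability vectors on $\mathbb F^d$. For every $l\in\mathbb F$,
$$\sum_{a,b}\alpha(a)\beta(b)\,\mathbf 1\{\langle a,b\rangle=l\}\le\frac1L+\sqrt{L^d\max\alpha\,\max\beta}.\tag{5}$$
To see this, expand the indicator in additive characters $\chi$. For $\chi\neq1$ the matrix $\chi(\langle a,b\rangle)$ has norm $L^{d/2}$.

For a random index $s$ in a finite set and a random variable $\xi$, the **table** $\operatorname{Tab}(s;\xi)$ is the array with entry $\xi$ at position $s$. Its other entries, the *decoys*, are fresh independent samples. They are uniform unless stated otherwise.

## 3. Proof of Theorem 2

The three terms in the last numerator of $Q_*$ lie in $\{0,\pm2\}$ and are never all nonzero. Hence $Q_*>0$. Summing over $y$ and $z$ shows that $Q_*$ is a probability law with $X$ uniform.

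### The source is not dominated

Suppose $J$ witnesses domination. Let $\phi(x,y)$ satisfy $\mathbb E[\phi|Z]=0$, scaled so that $|\phi|\le1$. Take $V$ constant, and let $U=\pm1$ with probabilities $(1\pm\phi)/2$. Then $H(U|Z)=1$, so (1) forces $\mathbb E[\phi|J]=0$.

Directly from the definition of $Q_*$,
$$\mathbb E[X_1Y_1|Z]=\mathbb E[X_2Y_2|Z]=\tfrac1{100},\qquad \mathbb E[X_1Y_2+X_2Y_1|Z]=0 .$$
Put $\alpha_i=\mathbb E[X_i|J]$ and $\beta_i=\mathbb E[Y_i|J]$. Conditional independence gives $\alpha_1\beta_1=\alpha_2\beta_2=1/100$ and $\alpha_1\beta_2=-\alpha_2\beta_1$. Then $10^{-4}=(\alpha_1\beta_2)(\alpha_2\beta_1)\le0$, a contradiction.

### There is no key

We compare second moments, as Sun, Bhatti and Elkouss [15] do for an ordinary variable $J$, but we replace $J$ by noncommuting matrices. A related matrix representation underlies the quantum zero-key state of [16].

Let $\tau$ be the normalized trace on real matrices, and let $\|\mathsf M\|^2=\tau(\mathsf M\mathsf M^{\top})$. Put
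$$e_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
These anticommute, and $I,e_1,e_2,e_1e_2$ are orthonormal. Define
$$\mathsf A_x=\frac14\Big(I+\frac{x_1e_1+x_2e_2}{10}\Big),\qquad \mathsf B_y=\mathsf A_y,\qquad \mathsf C_z=I+\frac{z_1e_1+z_2e_2}2+\frac{z_1z_2\,e_1e_2}{20}.$$
Expanding both sides gives
$$\sum_zQ_*(x,y,z)\,\mathsf C_z=\mathsf A_x\mathsf B_y .\tag{6}$$
In particular $Q_*(x,y)=\tau(\mathsf A_x\mathsf B_y)$. We claim that for all $x,y$ and all real $\mathsf M$,
$$\sum_zQ_*(x,y,z)\,\tau(\mathsf M\mathsf C_z)^2\le\tau(\mathsf M\mathsf A_x\mathsf M^{\top}\mathsf B_y).\tag{7}$$

By (6), replacing $\mathsf M$ by $\mathsf M+cI$ adds $2c\,\tau(\mathsf M\mathsf A_x\mathsf B_y)+c^2Q_*(x,y)$ to both sides. So assume $\tau(\mathsf M)=0$. Since $\|\mathsf C_z-I\|^2=0.5025$, the left side is at most $1.02\cdot0.5025\,\|\mathsf M\|^2/16$. The right side is at least $(1-\sqrt2/10)^2\|\mathsf M\|^2/16$. As $0.52<0.73$, this proves (7).

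Both sides of (7) are positive semidefinite quadratic forms in $\mathsf M$, and tensor products preserve the order of such forms. So (7) holds for $n$ copies, with $\mathsf A_{x^n}=\bigotimes_i\mathsf A_{x_i}$ and similarly for $\mathsf B$ and $\mathsf C$.

Consider any protocol for $W_*$ with one-bit outputs. Absorb the factor $4^n$ into $f$ in (3), and fix a transcript $F$ of positive probability. Put
$$\mathsf A^{(i)}=\sum_{x^n} f_{F,i}(x^n)\mathsf A_{x^n},\qquad \mathsf B^{(j)}=\sum_{y^n} g_{F,j}(y^n)\mathsf B_{y^n}.$$
Then $\Pr[F,K=i,K'=j]=\tau(\mathsf A^{(i)}\mathsf B^{(j)})$.

The matrix $\mathsf A=\mathsf A^{(0)}+\mathsf A^{(1)}$ is positive definite. Let $\mathsf M=\mathsf A^{(1)}\mathsf A^{-1}$, and let Eve compute $t=\tau(\mathsf M\mathsf C_{Z^n})$. We have
$$\mathsf M\mathsf A^{(0)}\mathsf M^\top\preceq\mathsf M\mathsf A\mathsf M^\top=\mathsf A^{(1)}\mathsf A^{-1}\mathsf A^{(1)}\preceq\mathsf A^{(1)}.$$
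So (7) gives
$$\mathbb E[t^2;\,F,K=K'=0]\le\Pr[F,K=1,K'=0].$$
The same argument with $I-\mathsf M$ gives
$$\mathbb E[(1-t)^2;\,F,K=K'=1]\le\Pr[F,K=0,K'=1].$$

Sum over $F$. By Markov's inequality, rounding $t$ lets Eve guess $K$ with error at most $5\Pr[K\ne K']$. Applying this to each bit of a longer key, Fano's inequality gives $H(K|F,Z^n)=o(\kappa_n)$. Hence $C(W_*)=S(Q_*)=0$. ∎

## 4. Dominated sources and the alternative

Let $\mathcal P$ be the compact set of product laws on $\mathcal X\times\mathcal Y$. Write $H_\mu(U|V)$ for the conditional entropy of a test run on the input law $\mu$.

**Lemma 5.** If $Q$ is not dominated, then some test satisfies
$$h_1:=\max_{\mu\in\mathcal P}H_\mu(U|V)<h_2:=H_Q(U|V,Z).$$

*Proof.* The functions $\varphi(\mu)=H_\mu(U|V)-H_Q(U|V,Z)$ are continuous on $\mathcal P$. They form a convex set, since one may choose between tests at random and include the choice in $V$.

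Suppose none of them is everywhere negative. Separate this set from the open cone of everywhere negative functions. The Hahn–Banach and Riesz theorems give a probability measure $\Lambda$ on $\mathcal P$ with $\int\varphi\,d\Lambda\ge0$ for every $\varphi$.

Fix $(x,y)$. Take $V=(X,Y)$, and let $U$ be a fair bit on input $(x,y)$ and constant otherwise. This test gives $\int\mu(x,y)\,d\Lambda\ge Q(x,y)$. Both sides sum to one over $(x,y)$, so equality holds.

Now draw $J\sim\Lambda$, and draw $(X,Y)$ from the law $J$. The pair has the correct marginal, and $J$ witnesses domination. ∎

**Proof that (b) ⇔ (c).** Suppose $J$ witnesses domination. Replace it by the conditional law of $(X,Y)$ given $J$, so that it takes values in $\mathcal P$. Every finite quantization $[J]$ still satisfies (1), and $I(X;Y|[J])\to0$ as the mesh shrinks. So $\Psi=0$.

Suppose instead that $Q$ is not dominated, and take the test of Lemma 5. If $I(X;Y|J)\to0$ along a sequence of variables $J$, Pinsker's inequality and uniform continuity give $H(U|V,J)\le h_1+o(1)$. The second term in $\Psi$ is then at least $h_2-h_1-o(1)$. Both terms are nonnegative, so $\Psi>0$. ∎

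**Proof that (b) ⇒ (a).** Take a protocol for $P\otimes Q$. Let $Z_P^n$ and $Z^n$ be Eve's samples from $P$ and $Q$. Apply (1) to the $i$-th sample of $Q$, with $U=K$ and $V=(F,Z_P^n,[J]_{<i},Z_{>i})$. Doing so for $i=1,\dots,n$ and then refining the quantization gives
$$H(K|F,Z_P^n,Z^n)\le H(K|F,Z_P^n,J^n).$$

By Markov's inequality, for some value $j^n$ both the conditional error probability and the conditional secrecy deficit are at most three times their averages. Given $J^n=j^n$, the two parties' samples from $Q$ are independent and can be generated privately. So the same rate is achievable from $P$ alone. ∎

We next amplify the gap in Lemma 5.

**Lemma 6.** Suppose $Q$ is not dominated. For all $L$ and $\epsilon>0$ there are an integer $m$ and a channel, called a *guard*, from $\mathcal X^m\times\mathcal Y^m$ to pairs $(r,o)$ with $r\in\{0,1\}^L$, such that:

1. For every input law under which the two blocks are independent, some function of $o$ equals $r$ with probability at least $1-\epsilon$.
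2. If the input is drawn from $Q^{\otimes m}$, then $H(r|o,Z^m)\ge L-1$.

*Proof.* Apply the test of Lemma 5 independently in each coordinate. Apply a uniformly random function $\mathsf h$ to $U^m$ to obtain $(r,e)$, where $e$ has $\lfloor m(h_1+h_2)/2\rfloor$ bits. Put $o=(V^m,\mathsf h,e)$. For large $m$, property 2 follows from typicality and the leftover hash lemma.

For property 1 we use the pinning argument of [17]. Fix the input law, write $\xi_t=(X_t,Y_t)$, and put $p=\lceil\sqrt m\rceil$ and $\gamma=(h_2-h_1)/5$. For any indices $t_0,\dots,t_p$, the chain rule gives
$$\sum_{j=1}^pI(\xi_{t_0};\xi_{t_j}|\xi_{t_1},\dots,\xi_{t_{j-1}})\le\log|\mathcal X||\mathcal Y|.$$
Averaging over independent uniform indices, we find a set $\mathcal I$ with $|\mathcal I|<p$ and
$$m^{-2}\sum_{t,t'}I(\xi_t;\xi_{t'}|\xi_{\mathcal I})=O(m^{-1/2}).$$
Implied constants do not depend on the input law.

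Given $\xi_{\mathcal I}$, the two blocks remain independent, so each $\xi_t$ has a law $\mu_t\in\mathcal P$. Put
$$q_t(u|v)=2^{-\gamma}P_{\mu_t}(u|v)+(1-2^{-\gamma})/|\mathcal U| .$$
The scores $-\log q_t(U_t|V_t)$ are bounded and have conditional mean at most $h_1+\gamma$. By Pinsker's inequality, their sum has expected conditional variance $O(m^{7/4})$. By Chebyshev's inequality, the sum exceeds $m(h_1+2\gamma)$ with probability $O(m^{-1/4})$.

For each value of $(\xi_{\mathcal I},V^m)$, at most $2^{m(h_1+2\gamma)}$ strings have a total score this small. Take the union over the values of $\xi_{\mathcal I}$. This gives a list of size $2^{m(h_1+2\gamma)+O(\sqrt m)}$, determined by $V^m$, that contains $U^m$ with probability $1-o(1)$. Since $e$ has $\lfloor m(h_1+2.5\gamma)\rfloor$ bits, it singles out $U^m$ from the list with probability $1-o(1)$. This determines $r$. ∎

## 5. Locks

Fix a power of two $k\ge2$. Put $L=k^2$ and $\ell=\log L$, and let $\mathbb F$ be the field with $L$ elements.

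**Definition.** A *lock* is a finite channel with two inputs $(A,B)$ and output $(G,\sigma,O)$, where $G\in\mathbb F$ and $\sigma\in\{0,1\}^L$. For every product law of $(A,B)$ there must be a decoder $d$ with
$$\Pr[G=l,\ d(O)\ne\sigma]\le2/L\qquad\text{for all }l\in\mathbb F.\tag{8}$$

Suppose Alice and Bob hold independent uniform inputs $A$ and $B$, and one independent sample of a source $Q'$. We say that $Q'$ *opens the lock with leakage* $\lambda$ if some protocol lets Bob learn $G$ while
$$H(\sigma|G,O,\Pi,Z')\ge L-\lambda .$$
Here $\Pi$ is the transcript and $Z'$ is Eve's part of the sample.

**Proposition 7.** If $Q$ is not dominated, then some tensor power of $Q$ opens some lock with leakage $2\ell+3$.

*Proof.* Take a guard with $\epsilon=1/(5L)$. Choose $M\ge2$ with
$$\big(1-(|\mathcal X||\mathcal Y|)^{-m}\big)^M\le1/L .$$
Finally let $N$ be large, and put $\nu=L^N$.

**The lock.** There are $M$ slots. The inputs are $A=(a_t,\bar x_t)_{t\le M}$ and $B=(b_t,\bar y_t)_{t\le M}$, where $a_t,b_t\in\mathbb F^N$, $\bar x_t\in\mathcal X^m$ and $\bar y_t\in\mathcal Y^m$. Write $\mathbf a=(a_t)$ and $\mathbf b=(b_t)$.

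The lock draws independent uniform $s_1,\dots,s_M\in\{0,1\}^L$ and $w\in\mathbb F^N$. It runs the guard on each pair $(\bar x_t,\bar y_t)$ to get $(r_t,o_t)$. It sets
$$G=\sum_t\langle a_t,b_t\rangle,\qquad\sigma=\bigoplus_ts_t .$$
The output $O$ consists of
$$T_0=\operatorname{Tab}((\sigma,w);\mathbf b)\qquad\text{and, for each }t,\qquad T_t=\operatorname{Tab}(s_t;a_t),\quad o_t,\quad s_t\oplus r_t .$$

**Proof of (8).** Fix a product input law, and let $\alpha,\beta$ be the laws of $\mathbf a,\mathbf b$. Call $\mathbf a$ *heavy* if $\alpha(\mathbf a)>\nu^{-3}$. Call $\mathbf b$ *heavy* if $\beta(\mathbf b)>\nu^{2-M}$. By (5),
$$\Pr[G=l,\text{ neither is heavy}]\le1/L+\nu^{-1/2}.\tag{9}$$

If $T_0$ has a heavy entry, the decoder outputs the first component of the index of such an entry. There are at most $\nu^{M-2}$ heavy vectors, so some decoy is heavy with probability at most $2^L/\nu$. Outside this event, the decoder is correct whenever $\mathbf b$ is heavy.

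If $T_0$ has no heavy entry, the decoder estimates every $s_t$ and adds the estimates. Put $\mathbf T=(T_1,\dots,T_M)$. Call slot $t$ *doubtful* if $\max_s\Pr[s_t=s|\mathbf T]<1-\epsilon/M$.

- In a slot that is not doubtful, the estimate is the most likely value given $\mathbf T$.
- In a doubtful slot, the decoder estimates $r_t$ from $o_t$ and uses $s_t\oplus r_t$. Lemma 6 applies conditionally on $\mathbf T$, because $\mathbf T$ depends only on $A$ and on randomness independent of $B$ and the guards.

Consequently
$$\Pr[\text{at most three slots are doubtful and some estimate is wrong}]\le4\epsilon.\tag{10}$$

It remains to show that a heavy $\mathbf a$ rarely comes with more than three doubtful slots. Call slot $t$ *predictable in* $\mathbf a$ if $\alpha(a_t|a_{<t})>\nu^{-3/4}$, taking the conditional law to be uniform on null histories. A heavy $\mathbf a$ has at most three unpredictable slots.

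For an index vector $\mathbf s'$ put $\mathbf a(\mathbf s')=(T_t(s'_t))_t$, so that $\mathbf a=\mathbf a(\mathbf s)$. Condition on $(\mathbf a,\mathbf s)$ and fix $\mathbf s'$ with $s'_t\ne s_t$. Then $T_t(s'_t)$ is uniform and independent of the earlier tables. So slot $t$ is predictable in $\mathbf a(\mathbf s')$ with probability at most $\nu^{-1/4}$.

Let $\hat{\mathbf s}$ be a conditionally independent copy of $\mathbf s$ given $\mathbf T$. Exchange $\mathbf s$ with $\hat{\mathbf s}$, and take a union bound over $\mathbf s'$:
$$\Pr[\hat s_t\ne s_t,\ t\text{ predictable in }\mathbf a]=\Pr[\hat s_t\ne s_t,\ t\text{ predictable in }\mathbf a(\hat{\mathbf s})]\le2^{LM}\nu^{-1/4}.$$
In a doubtful slot, $\Pr[\hat s_t\ne s_t|\mathbf T,\mathbf s]\ge\epsilon/M$. Hence
$$\Pr[\text{some slot is both doubtful and predictable in }\mathbf a]\le M^2\epsilon^{-1}2^{LM}\nu^{-1/4}.\tag{11}$$

Together with the decoy bound, (9)–(11) show that the left side of (8) is at most $1/L+4\epsilon+o(1)$ as $N\to\infty$. The estimate is uniform in the input law. This proves (8) for large $N$.

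**Opening the lock.** Use $M$ samples $(\bar x'_t,\bar y'_t,\bar z'_t)$ of $Q^{\otimes m}$. As in [9, 18], the parties select on equality: Alice announces $\{t:\bar x_t=\bar x'_t\}$ and Bob announces $\{t:\bar y_t=\bar y'_t\}$.

If the sets are disjoint, Alice announces $\mathbf a$. This has probability at most $1/L$, so it contributes at most one bit of leakage.

Otherwise let $u$ be the first common slot. Alice announces $a_t$ for all $t\ne u$, Bob announces $b_u$, and Alice announces $\langle a_u,b_u\rangle$. Bob now knows $G$.

Condition on the two announced sets. Then $(\bar x_u,\bar y_u,\bar z'_u)$ has law $Q^{\otimes m}$ and is independent of the other slots. Let $\mathcal E$ be Eve's view with $T_0$, $G$ and $\langle a_u,b_u\rangle$ removed, and with $(s_t)_{t\ne u}$ added.

Since $a_u$ is uniform, $T_u$ is independent of $s_u$ and the rest of $\mathcal E$. Therefore
$$H(\sigma|\mathcal E)=H(r_u|o_u,\bar z'_u)\ge L-1 .$$

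Given $(\sigma,\mathcal E)$, the density of $T_0$ relative to a uniform table equals the number of $w'$ for which the $u$-th component of $T_0(\sigma,w')$ is $b_u$. Under the true law, this number has mean at most 2. Jensen's inequality gives $I(\sigma;T_0|\mathcal E)\le1$.

The two removed field elements leak at most $2\ell$ bits. The total leakage is at most $2\ell+3$. ∎

## 6. From a lock to a channel

Given any lock, define a channel $W$ as follows. Alice inputs $A$ and words $X_l\in\{0,1\}^k$ for $l\in\mathbb F$. The channel draws a uniform $B$ and runs the lock on $(A,B)$.

It also draws noise $R_l=(E_l,E'_l)\in\{0,1\}^{2k}$, with all bits independent and Bernoulli$(1/4)$. Let $\rho$ be the law of $R_l$, and let $R=(R_l)_l$. Set
$$J_l=X_l\oplus E_l,\qquad Y_l=J_l\oplus E'_l .$$
Bob receives $B$ and $(Y_l)_l$. Eve receives
$$Z=\big(G,\ O,\ (J_l)_{l\ne G},\ \Theta,\ \Theta'\big),\qquad \Theta=\operatorname{Tab}(J_G;R),\quad\Theta'=\operatorname{Tab}(J_G;\sigma).$$
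The decoys in $\Theta$ have law $\rho^{\otimes L}$.

**Proposition 8.** If $Q'$ opens the lock with leakage $\lambda$, then $S(P_W\otimes Q')\ge k/22-\ell-1-\lambda$.

*Proof.* Open the lock, and put $Y^\circ=(G,Y_G)$. The bits of $X_l\oplus Y_l$ are Bernoulli$(3/8)$, so $H(Y^\circ|X)\le\ell+k\,h(3/8)$.

Given $G$, the word $J_G$ is uniform and independent of $\Theta$, whose entries are i.i.d. The pair $(J_G,\Theta)$ is also independent of the rest of Eve's view apart from $\Theta'$.

Two conditionally independent copies of $Y_G$ given $(G,\Theta)$ coincide with probability at most $2\cdot2^{-k}$. Indeed, equal table indices contribute $2^{-k}$, and distinct indices contribute at most $2^{-k}$. Thus $H(Y_G|G,\Theta)\ge k-1$.

Given all the words and the rest of Eve's view, the entropy of $\Theta'$ is within $\lambda$ of its maximum. So revealing $\Theta'$ lowers the entropy of $Y_G$ by at most $\lambda$. Now apply (4), using $1-h(3/8)>1/22$. ∎

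The converse needs one inequality. Let $\pi$ be the law of a triple of bits $(J,X,Y)$, where $J$ is uniform and $X,Y$ are independent copies of $J$ with flip probability $1/4$. For a law $\mu$ on $d$ such triples, write $D=D(\mu\|\pi^{\otimes d})$. Write $D_J$, $D_{XY}$, $D_{J|XY}$ and $D_{XY|J}$ for the corresponding marginal and conditional divergences.

**Lemma 9.** $D_J\le5\,(D_{J|XY}+D_{XY|J})$.

*Proof.* Under $\pi$, the bit $J$ can be generated from $(X,Y)$ by choosing one of the two bits at random and flipping it with probability $1/10$. The chosen bit is uniform and has correlation $4/5$ with $J$.

The two-function hypercontractive inequality [19, Chapter 10] states that $\mathbb E[fg]\le\|f\|_{1+c}\|g\|_{1+c}$ for functions of $c$-correlated uniform strings. Conditional expectation contracts norms, so under $\pi^{\otimes d}$,
$$\mathbb E[f(X,Y)g(J)]\le\|f\|_{9/5}\|g\|_{9/5}.$$

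Take $f$ and $g$ to be the $5/9$ powers of the marginal densities of $\mu$ relative to $\pi^{\otimes d}$. The right side is then 1, and the Gibbs variational inequality gives $\frac59(D_{XY}+D_J)\le D$. Hence
$$D_{J|XY}+D_{XY|J}=2D-D_{XY}-D_J\ge D/5\ge D_J/5 .\qquad∎$$

**Proposition 10.** For every lock, $C(W)\le20\log k+28$.

*Proof.* Take a protocol with $n$ uses, key length $O(n)$ and vanishing error. Bold letters $\mathbf X,\mathbf Y,\mathbf J,\mathbf R$ denote all the words and noises, indexed by $(i,l)\in[n]\times\mathbb F$. Put $\Omega=(F,\mathbf J,\mathbf R)$. The factorization (3) gives four facts.

- **(i)** Given $(F,\mathbf J)$, the keys are independent. So $\eta:=H(K|F,\mathbf J)\le H(K|K')=o(n)$.
- **(ii)** Given $\Omega$, the inputs $A_i,B_i$ are independent, and $(G_i,\sigma_i,O_i)$ is generated from them by the lock.
- **(iii)** Given $(F,K,\mathbf X,\mathbf Y)$, the law of $\mathbf J$ is the bitwise product $\pi(\mathbf J|\mathbf X,\mathbf Y)$.
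- **(iv)** Given all other variables, the decoys in the tables $\Theta_i,\Theta_i'$ are independent with their original laws.

By (ii), choose a decoder $d_{i,\omega}$ satisfying (8) conditionally on $\Omega=\omega$. For null $\omega$, choose it arbitrarily. Order the pairs $(i,l)$ lexicographically, and put
$$\delta_{il}=\log\frac{\Pr[R_{il}\mid F,\mathbf J,R_{<il}]}{\rho(R_{il})}.$$
On null histories take the conditional law to be $\rho$. Then $\delta_{il}$ is defined for every value of $\Omega$.

Call use $i$ *exposed* if
$$\sum_l\delta_{il}>L\qquad\text{or}\qquad d_{i,\Omega}(O_i)=\sigma_i.\tag{12}$$
Let $\mathcal D$ be the set of exposed uses. Put $\Gamma=\{(i,G_i):i\notin\mathcal D\}$, and let $\bar\Gamma$ be its complement in $[n]\times\mathbb F$. Note that $H(\Gamma)\le n\log(L+1)$.

**Step 1: Eve almost recovers the missing words in exposed uses.**

A *candidate* is a vector $c\in(\{0,1\}^k)^n$ of guesses for the missing words. The true candidate is $c^*=(J_{i,G_i})_i$. For any $c$, Eve can fill in $\mathbf J$, read $R_i=\Theta_i(c_i)$ and $\sigma_i=\Theta'_i(c_i)$, and evaluate (12). Let $\mathcal D(c)$ be the resulting set, so that $\mathcal D(c^*)=\mathcal D$. Put
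$$t(c)=|\{i\in\mathcal D(c):c_i\ne c_i^*\}| .$$

Condition on everything except the decoys in the tables $\Theta_i,\Theta'_i$, and fix $c$. Reveal the entries $\Theta_i(c_i)$ in order. When $c_i\ne c_i^*$ the entry is a fresh decoy, so $2^{\sum_l\delta_{il}}$ has conditional mean one. The first condition in (12) therefore has conditional probability at most $2^{-L}$.

Next reveal the entries $\Theta'_i(c_i)$. When $c_i\ne c_i^*$, the second condition in (12) has conditional probability $2^{-L}$. It follows that $\mathbb E\,2^{Lt(c)}\le4^n$. Summing over the $2^{kn}$ candidates and applying Jensen's inequality gives
$$\mathbb E\max_ct(c)\le(k+2)n/L .$$

Tell Eve $\mathcal D$, using $n$ bits. She picks the first $c$ with $\mathcal D(c)=\mathcal D$. Tell her at which positions of $\mathcal D$ it is wrong, using $n$ bits, and give her the correct words there, using $k\,t(c)$ bits. She now knows $\Gamma$ and $J_{\bar\Gamma}$. Since $L=k^2$,
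$$H(\Gamma,J_{\bar\Gamma}|F,Z^n)\le2n+k(k+2)n/L\le4n.\tag{13}$$

**Step 2: the noise on $\Gamma$ is nearly undisturbed.**

By (8),
$$\Pr[(i,l)\in\Gamma\mid\Omega]\le\frac2L\,\mathbf 1\Big\{\sum_{l'}\delta_{il'}\le L\Big\}.$$
On the event in the indicator, $\sum_l\delta_{il}^+\le L+\sum_l\delta^-_{il}$. Also $\mathbb E\delta_{il}^-\le\mathbb E\,2^{-\delta_{il}}\le1$. Therefore
$$\mathbb E\sum_{(i,l)\in\Gamma}\delta_{il}\le4n.\tag{14}$$

**Step 3: the key depends little on $J_\Gamma$.**

Put $\Xi=(F,K,\Gamma,J_{\bar\Gamma})$. We apply Lemma 9 to the conditional law of $(J_\Gamma,X_\Gamma,Y_\Gamma)$ given $\Xi$, and average over $\Xi$.

Conditioning reduces entropy, so
$$\mathbb E D_{J|XY}\le\mathbb E\log\frac1{\pi(J_\Gamma|X_\Gamma,Y_\Gamma)}-H(J_\Gamma|\Xi,\mathbf X,\mathbf Y).$$
Add to the right side the nonnegative divergence
$$\mathbb E\log\frac1{\pi(J_{\bar\Gamma}|X_{\bar\Gamma},Y_{\bar\Gamma})}-H(J_{\bar\Gamma}|F,K,\Gamma,\mathbf X,\mathbf Y).$$
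By (iii), the sum equals $I(\mathbf J;\Gamma|F,K,\mathbf X,\mathbf Y)$. Thus
$$\mathbb ED_{J|XY}\le H(\Gamma).\tag{15}$$

Given $J_\Gamma$, the pair $(X_\Gamma,Y_\Gamma)$ is in bijection with $R_\Gamma$. The chain rule and the fact that conditioning reduces entropy give
$$\mathbb ED_{XY|J}\le\mathbb E\sum_{(i,l)\in\Gamma}\left(\delta_{il}+\log\frac{\Pr[R_{il}\mid F,\mathbf J,K,\Gamma,R_{<il}]}{\Pr[R_{il}\mid F,\mathbf J,R_{<il}]}\right).$$
The logarithm has nonnegative conditional mean given $(F,\mathbf J,K,\Gamma,R_{<il})$. So we may extend its sum to all pairs $(i,l)$. That sum has mean $I(\mathbf R;K,\Gamma|F,\mathbf J)\le\eta+H(\Gamma)$. With (14),
$$\mathbb ED_{XY|J}\le4n+\eta+H(\Gamma).\tag{16}$$

Finally, $\mathbb ED_J=k\,\mathbb E|\Gamma|-H(J_\Gamma|\Xi)$. By (i), Lemma 9, (15) and (16),
$$H(K|F,\Gamma,J_{\bar\Gamma})\le\eta+I(K;J_\Gamma|F,\Gamma,J_{\bar\Gamma})\le\eta+\mathbb ED_J\le6\eta+20n+10H(\Gamma).$$
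Adding (13) gives
$$H(K|F,Z^n)\le n\big(24+10\log(k^2+1)\big)+o(n)\le n(20\log k+28)+o(n).\qquad∎$$

## 7. Completing the proofs

**Theorem 1.** Section 4 proved (b) ⇔ (c) and (b) ⇒ (a). If $Q$ is not dominated, Propositions 7, 8 and 10 give (2). For large $k$ this says $S(P_W\otimes Q^{\otimes m})>S(P_W)$. Applying (a) $m$ times would give equality, so (a) fails. ∎

**Corollary 3.** Apply (2) to $Q_*$, and put $Q=Q_*^{\otimes m}$. By Theorem 2, this source and the channel $W_*^{\otimes m}$ have capacity zero.

Let $W^\theta$ act as $W$ with probability $\theta$, and otherwise send an erasure symbol to both Bob and Eve. Alice can simulate $W^\theta$ by tossing the coin herself and announcing it, so $C(W^\theta)\le\theta\,C(W)$. Bob can announce the unerased positions, so $S(P_{W^\theta}\otimes Q)\ge\theta\,S(P_W\otimes Q)$. Take $\theta=k^{-1/2}$ and let $k\to\infty$.

If a subadditive bound $\Phi$ satisfied $S\le\Phi\le cS$, we would have $1/\varepsilon<\Phi(P)+\Phi(Q)\le c\varepsilon$ for every $\varepsilon$. This is impossible. The argument for $C$ is the same. ∎

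**Theorem 4.** A simpler lock suffices. Let $A,B\in\mathbb F^N$ and $\nu=L^N$. Put $G=\langle A,B\rangle$, let $\sigma$ be uniform, and put $O=\operatorname{Tab}(\sigma;(A,B))$.

For a product input law, call a value of $A$ or $B$ heavy if its probability exceeds $\nu^{-2/3}$. The decoder outputs the index of an entry with a heavy component. By (5) and a union bound over decoys, the left side of (8) is at most
$$1/L+\nu^{-1/6}+2^{L+1}\nu^{-1/3}.$$
So this is a lock for large $N$. Let $W_1$ be its channel, to which Proposition 10 applies.

The channel $W_2$ takes $(A',c)\in\mathbb F^N\times\mathbb F$. It gives Bob $(B',\langle A',B'\rangle,c)$ with $B'$ uniform, and gives Eve nothing. The bound $C\le\max_{P_X}I(X;Y)$ of [2] yields $C(W_2)\le2\ell=4\log k$.

The joint protocol uses Beaver's masking trick [20]. At time $i$, Alice sends a uniform input to $W_1$ and sends $(A_i,c_i)$ to $W_2$, starting with $c_1=0$. Bob announces $B_i+B'_i$, and Alice sets $c_{i+1}=\langle A_i,B_i+B'_i\rangle$. One step later Bob knows
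$$G_i=c_{i+1}-\langle A_i,B'_i\rangle .$$

The announcements are uniform and independent of all variables of $W_1$. Since $O$ is independent of $\sigma$, the leakage is at most $H(G)\le\ell$. The proof of Proposition 8 gives
$$H(Y^\circ|Z)-H(Y^\circ|X)> k/22-2\ell-1 .$$

Bob hashes $Y_1^\circ,\dots,Y^\circ_{n-1}$ into a public message and a key. The message has rate just above $H(Y^\circ|X)$, and the two together have rate just below $H(Y^\circ|Z)$. By Slepian–Wolf coding and the leftover hash lemma, some fixed hash lets Alice decode while making $(K,F)$ exponentially close to uniform and independent of $Z^n$.

Finally, $(K,F)$ has $O(n)$ bits and $Z^n$ has law exactly $P_Z^{\otimes n}$. So the stated divergence tends to zero. ∎

## 8. What remains open

We do not obtain two sources that both have capacity exactly zero but have positive capacity together. In Corollary 3, one capacity is zero and the other is only shown to be arbitrarily small.

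Theorem 1 characterizes the sources that are useless in every combination. It does not characterize the larger class with $S=0$. Theorem 4 concerns the covert regime with linear key length, and we make no claim about the square-root regime studied in [1].

## References

1. M. Tahmasbi and M. R. Bloch, *Covert secret key generation with an active warden*, arXiv:1901.02044.
2. U. Maurer, *Secret key agreement by public discussion from common information*, IEEE Trans. Inf. Theory 39 (1993).
3. R. Ahlswede and I. Csiszár, *Common randomness in information theory and cryptography, Part I*, IEEE Trans. Inf. Theory 39 (1993).
4. A. Gohari and V. Anantharam, *Information-theoretic key agreement of multiple terminals, Part I*, IEEE Trans. Inf. Theory 56 (2010).
5. A. Gohari, O. Günlü and G. Kramer, *Coding for positive rate in the source model key agreement problem*, IEEE Trans. Inf. Theory 66 (2020).
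6. H. Abin and A. Gohari, *On the source model key agreement problem*, arXiv:2502.00294.
7. J. Pauwels, N. Gisin and R. Renner, *Bipartite bound information exists*, arXiv:2607.25838.
8. N. Gisin and S. Wolf, *Linking classical and quantum key agreement: is there "bound information"?*, CRYPTO 2000.
9. G. Prettico and A. Acín, *Can bipartite classical information resources be activated?*, arXiv:1203.1445.
10. A. Acín, J. I. Cirac and Ll. Masanes, *Multipartite bound information exists and can be activated*, Phys. Rev. Lett. 92 (2004).
11. J. Nötzel, M. Wiese and H. Boche, *The arbitrarily varying wiretap channel: secret randomness, stability and super-activation*, arXiv:1501.07439.
12. G. Smith and J. Smolin, *Extensive nonadditivity of privacy*, Phys. Rev. Lett. 103 (2009).
13. U. Maurer and S. Wolf, *Information-theoretic key agreement: from weak to strong secrecy for free*, EUROCRYPT 2000.
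14. B. Chor and O. Goldreich, *Unbiased bits from sources of weak randomness and probabilistic communication complexity*, SIAM J. Comput. 17 (1988).
15. S. Sun, D. Bhatti and D. Elkouss, *Existence of bound secrecy in six-state quantum key distribution*, arXiv:2611.37185.
16. OpenAI, *Entanglement with zero distillable secret key in local dimension ten*, preprint (2026), github.com/openai/math.
17. A. Montanari, *Estimating random variables from random sparse observations*, Eur. Trans. Telecommun. 19 (2008).
18. Ll. Masanes and A. Winter, *A non-distillability criterion for secret correlations*, Quantum Inf. Comput. 10 (2010).
19. R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
20. D. Beaver, *Efficient multiparty protocols using circuit randomization*, CRYPTO 1991.
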